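\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\T}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\e}{\mathbf e}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Ext}{\operatorname{Ext}}
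\newcommand{\supp}{\operatorname{supp}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Inn}{\operatorname{In}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}

\title[Local limit theorem for random mapping classes]{The local limit theorem and the Berry--Esseen bound for random mapping classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a random walk on the mapping class group of a surface of finite type, whose steps generate the group as a semigroup. We prove the local limit theorem for its Teichm\"uller displacement and for the logarithm of its stretch factor under a finite second moment. Under a finite third moment, we prove the Berry--Esseen bound with rate $n^{-1/2}$. These results sharpen the central limit theorems of Horbez and Choi.

The method applies to every non-elementary random walk, and gives a necessary and sufficient condition for the local limit theorem for stretch factors. It also covers Thurston's metric, lengths of curves and intersection numbers, and shows that the drift is an analytic function of a finitely supported step distribution.
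\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Random products of isometries often behave like sums of independent real random variables, and a basic problem is to decide how far this comparison goes. This paper examines it at bounded scales, for the action of the \emph{mapping class group} on Teichm\"uller space.

Let $S$ be a connected orientable surface of genus $\mathsf g$ with $\mathsf p$ punctures, where $3\mathsf g-3+\mathsf p\ge1$. Its mapping class group $\Mod(S)$ acts on the Teichm\"uller space $\T$, preserving the Teichm\"uller metric $d$. Fix $o\in\T$. The translation length of $g\in\Mod(S)$ is $\tau(g):=\lim_k d(o,g^ko)/k$. If $g$ is pseudo-Anosov, then $e^{\tau(g)}$ is its \emph{stretch factor}.

A probability measure $\mu$ on $\Mod(S)$ defines the random walk
$$
\omega_n:=g_1\cdots g_n,
$$
where the $g_j$ are independent with law $\mu$. Let $\Gamma_\mu$ be the semigroup generated by $\supp\mu$. We call $\mu$ \emph{non-elementary} if $\Gamma_\mu$ contains two pseudo-Anosov elements without a common fixed point in the Thurston boundary. It has a finite \emph{$k$-th moment} if $\sum_g\mu(g)d(o,go)^k<\infty$. With a finite first moment, $d(o,\omega_no)/n$ converges almost surely to a constant $L$, the \emph{drift}.

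Kaimanovich and Masur proved that non-elementary walks converge to the Thurston boundary \cite{KM}. Rivin \cite{Riv} and Maher \cite{Mah} showed that $\omega_n$ is typically pseudo-Anosov. The drift is also the exponential growth rate of lengths of curves, by Karlsson \cite{Kar}, and of stretch factors, by Dahmani--Horbez \cite{DH}. Fluctuations on the scale $\sqrt n$ were described by Horbez for the displacement and by Choi for the translation length; see also Mathieu--Sisto \cite{MS}.

\begin{theorem}[\cite{Hor}, \cite{Choi}]\label{thm:CLT}
Let $S$ be closed and let $\mu$ be non-elementary with finite second moment. For some $\sigma\ge0$, both
$$
\frac{d(o,\omega_no)-nL}{\sqrt n}\quad\text{and}\quad\frac{\tau(\omega_n)-nL}{\sqrt n}
$$
converge in law to the centered Gaussian of variance $\sigma^2$.
\end{theorem}

Theorem \ref{thm:CLT} does not distinguish stretch factors whose ratio is $e^{o(\sqrt n)}$, and it gives no rate. For sums of independent variables, these two issues are settled by the local limit theorem \cite{Sto} and by the Berry--Esseen bound. For products of random matrices, Le Page proved both under an exponential moment \cite{LP}; see also \cite{GQX}. Dinh--Kaufmann--Wu reached the classical moment conditions in $\operatorname{SL}_2(\C)$ \cite{DKW}, and Cai--Shao--Xiao--Zhang recently did so for the Berry--Esseen bound in all dimensions \cite{CSXZ}.

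When $3\mathsf g-3+\mathsf p=1$, the walk $\omega_n$ is essentially a product of $2\times2$ matrices. On larger surfaces, the action on measured laminations is only piecewise linear, and $\T$ is not Gromov hyperbolic. As far as we know, the following questions have remained open there, even for the uniform measure on a finite symmetric generating set.

\begin{question}\label{q:LLT}
Do $d(o,\omega_no)$ and $\tau(\omega_n)$ satisfy the local limit theorem?
\end{question}

\begin{question}\label{q:BE}
Does the convergence in Theorem \ref{thm:CLT} take place at the rate $n^{-1/2}$?
\end{question}

For isometric actions in general, the question of a Berry--Esseen bound is also raised by Corso \cite{Cor}.

\subsection{Main results for generating measures}

We answer both questions affirmatively, under the same moment conditions as for independent sums.

\begin{theorem}\label{thm:LLT}
Suppose that $\Gamma_\mu=\Mod(S)$ and that $\mu$ has finite second moment. Let $F_n$ be either $d(o,\omega_no)$ or $\tau(\omega_n)$. There is $\sigma>0$ such that for all $a<b$,
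\begin{equation}\label{eq:LLT}
\lim_{n\to\infty}\sup_{y\in\R}\left|\sigma\sqrt{2\pi n}\;\Prob\big(F_n-nL-y\in[a,b]\big)-(b-a)e^{-\frac{y^2}{2\sigma^2n}}\right|=0.
\end{equation}
\end{theorem}

For example, the stretch factor of $\omega_n$ lies between $e^{nL}$ and $2e^{nL}$ with probability asymptotic to $(\log2)/(\sigma\sqrt{2\pi n})$. The moment condition cannot be relaxed, since the central limit theorem already fails without it \cite{Choi}.

\begin{theorem}\label{thm:BE}
In the setting of Theorem \ref{thm:LLT}, suppose that $\mu$ has finite third moment. There is $C>0$ such that for all $n\ge1$,
\begin{equation}\label{eq:BE}
\sup_{y\in\R}\left|\Prob\Big(\frac{F_n-nL}{\sigma\sqrt n}\le y\Big)-\frac1{\sqrt{2\pi}}\int_{-\infty}^ye^{-u^2/2}\,du\right|\le\frac C{\sqrt n}.
\end{equation}
\end{theorem}

\subsection{Beyond generating measures}

For a general $\mu$, the outcome is governed by a subgroup of $\R$ that compares translation lengths of products having the same total number of steps.

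\begin{definition}\label{def:Delta}
Let $\Delta(\mu)<\R$ be the group of all finite sums $\sum_jm_j\tau(g_j)$, where $g_j\in(\supp\mu)^{n_j}$ is pseudo-Anosov, $m_j\in\Z$, and $\sum_jm_jn_j=0$.
\end{definition}

We also enlarge the list of quantities. The \emph{observables} of Definition \ref{def:obs} include the following functions of $g$:
$$
d(X,gY),\quad d_{\rm Th}(gY,X),\quad\tau(g),\quad\log\ell_X(g\gamma),\quad\log\max\{1,i(\gamma,g\gamma')\}.
$$
Here $X,Y\in\T$, $\gamma$ and $\gamma'$ are essential simple closed curves, $d_{\rm Th}$ is Thurston's asymmetric metric, $\ell_X$ is hyperbolic length, and $i$ is the geometric intersection number.

\begin{theorem}\label{thm:general}
Let $\mu$ be non-elementary, let $F$ be an observable, and put $F_n:=F(\omega_n)$.
\begin{enumerate}
\item If $\Delta(\mu)$ is dense and $\mu$ has finite second moment, then \eqref{eq:LLT} holds.
\item If $\Delta(\mu)\ne\{0\}$ and $\mu$ has finite third moment, then \eqref{eq:BE} holds.
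\item If $\Delta(\mu)$ is dense, then for each $c>0$ the law of $F_n$ modulo $c$ converges to the uniform law. No moment is needed here.
\end{enumerate}
In (1) and (2), $L$ is the drift and $\sigma>0$ depends only on $\mu$.
\end{theorem}

For $F=\tau$, the conditions on $\Delta(\mu)$ in (1) and (2) are also necessary (Remark \ref{rem:necessary}). They hold in the usual situations.

\begin{proposition}\label{prop:Delta}
Let $\mu$ be non-elementary.
\begin{enumerate}
\item If $\Gamma_\mu$ contains a nonzero power of a Dehn twist, then $\Delta(\mu)$ is dense.
\item If $\Gamma_\mu$ is a group, then there is $p\ge1$ such that $p\,\tau(g)\in\Delta(\mu)$ for all pseudo-Anosov $g\in\Gamma_\mu$. In particular, $\Delta(\mu)\neq\{0\}$.
\end{enumerate}
\end{proposition}

Part (1) covers $\Mod(S)$, its subgroups of finite index, and the Torelli group of a closed surface. Translation lengths of pseudo-Anosov elements in a non-elementary subgroup generate a dense subgroup of $\R$ (\cite{GekMa}, \cite{CKspec}). With (2), this makes $\Delta(\mu)$ dense whenever $\Gamma_\mu$ is a non-elementary group. That non-arithmeticity theorem is used nowhere else in this paper.

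Finally, Masai studied the continuity of the drift as a function of $\mu$ \cite{Mas}. We obtain the counterpart of the analyticity theorems of Peres for matrices \cite{Per} and of Gou\"ezel for hyperbolic groups \cite{GouA}.

\begin{theorem}\label{thm:analytic}
On the open simplex of non-elementary probability measures with a given finite support, the drift $L$ and the variance $\sigma^2$ are real-analytic.
\end{theorem}

\subsection{On the proof}

The starting point is the method by which Choi and Kim classify horospherical invariant measures (\cite{CK}, \cite{CKML}). They align a loxodromic element with a typical ray and insert one more copy of it. By a \emph{squeezing} property, the insertion moves the Busemann cocycle by almost exactly the translation length. Since translation lengths generate a dense subgroup, an ergodic invariant measure becomes quasi-invariant under all translations \cite[Section 4]{CK}.

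A local limit theorem is also a statement of translation invariance: it says that the law of $F_n$ looks locally like Lebesgue measure. We therefore perform the insertion on sample paths. This produces pairs of paths with the same number of steps and nearly the same endpoint in the Thurston boundary, whose cocycles differ by nearly a prescribed element of $\Delta(\mu)$. Such pairs cause cancellation in the characteristic function.

The events in \eqref{eq:LLT} have probability of order $n^{-1/2}$, so qualitative squeezing is not enough. The geometric heart of this paper is an \emph{exponential} squeezing estimate for intersection numbers (Theorem \ref{thm:squeeze}). It comes from the fact that the intersection form has finite rank on a compact product of filling pairs. This is a coordinate-free relative of the bilinearity of intersection numbers for train tracks that hit efficiently \cite{PH}. It requires no assumption on the strata of the pseudo-Anosov elements involved.

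On the probabilistic side, we extract Schottky steps from the walk as in \cite{BMSS}, \cite{GouP} and \cite{Choi}. That most of them stay aligned, with exponential bounds and without moments, is the principle behind Gou\"ezel's pivoting technique \cite{GouP}; see \cite{Pen} for matrices. We prove the version we need by a union bound. The rest follows the spectral method of Nagaev, Guivarc'h and Le Page \cite{LP}. As in \cite{DKW}, low moments become accessible through a norm that is invariant under the group. Their norm is of Sobolev type, while ours is defined by random Schottky words.

\subsection{Organization}
Section \ref{sec:prelim} collects facts on measured laminations and proves Proposition \ref{prop:Delta}. Exponential squeezing and simultaneous alignment are established in Section \ref{sec:squeeze}. Section \ref{sec:gap} contains the insertion argument and the resulting spectral gap. In Section \ref{sec:ends}, all observables are compared with a single cocycle. The theorems above are deduced in Section \ref{sec:limit}.

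\subsection{Notation}
We write $\e(u):=\exp(\sqrt{-1}\,u)$ and $\osc_Au:=\sup_{x,y\in A}|u(x)-u(y)|$. The constants $C>0$ and $\theta\in(0,1)$ may change from line to line.

\section{Basic geometry of measured laminations}\label{sec:prelim}

General references for this section are \cite{FLP}, \cite{PH} and \cite{Iva}.

\subsection{Intersection numbers and length functions}

Let $\ML$ be the space of nonzero compactly supported measured laminations on $S$, and let $\PML$ be its projectivization. We use one letter for a lamination and its class. We identify $\PML$ with a round sphere of dimension $6\mathsf g-7+2\mathsf p\geq 1$. A \emph{ball} is a round ball whose complement is again a ball.

The intersection number $i$ is continuous, symmetric, homogeneous in each variable and $\Mod(S)$-invariant, and $i(x,x)=0$. A pair $(\xi,x)$ \emph{fills} if $i(\xi,\nu)+i(x,\nu)>0$ for all $\nu\in\ML$. This is an open condition, and it implies $i(\xi,x)>0$. A set of pairs fills if each of its elements does.

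Fix a finite set $\cA$ of curves such that $x\mapsto(i(\alpha,x))_{\alpha\in\cA}$ is injective on $\ML\cup\{0\}$. Put
$$
|x|:=\sum_{\alpha\in\cA}i(\alpha,x),\qquad
\langle x,y\rangle:=\frac{i(x,y)}{|x||y|},\qquad
\mathsf d(x,y):=\sum_{\alpha\in\cA}\left|\frac{i(\alpha,x)}{|x|}-\frac{i(\alpha,y)}{|y|}\right|.
$$
Then $\mathsf d$ is a metric on $\PML$. A \emph{length function} is a positive function $f$ on $\ML$, homogeneous of degree one, such that $f/|\cdot|$ is Lipschitz for $\mathsf d$.

\begin{fact}\label{fact:length}
For $X\in\T$, the hyperbolic length $\ell_X$ and the square root $\Ext_X^{1/2}$ of the extremal length are length functions.
\end{fact}

Indeed, the embedding given by $\cA$ is piecewise linear in Dehn--Thurston coordinates, hence bi-Lipschitz on $\{|x|=1\}$. In these coordinates, $\ell_X$ is locally Lipschitz by \cite{LS1}, and $i$ is locally Lipschitz by \cite{Ree} or \cite{LS2}. Finally, $\Ext_X(x)^{1/2}=\max\{i(\xi,x):\Ext_X(\xi)=1\}$ by \cite{GarMas}.

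\begin{definition}\label{def:obs}
An \emph{observable} is a function $F:\Mod(S)\to\R$ of one of the following types, where $f$ and $f'$ are length functions:
\begin{enumerate}
\item[(O1)] $F(g)=\log f(g\gamma)$ for some $\gamma\in\ML$;
\item[(O2)] $F(g)=\log\max\{1,i(\gamma,g\gamma')\}$ for some curves $\gamma,\gamma'$;
\item[(O3)] $F(g)=\log\max_{x\in\ML}f(gx)/f'(x)$;
\item[(O4)] $F(g)=\tau(g)$.
\end{enumerate}
\end{definition}

Kerckhoff's formula $d(X,Y)=\frac12\log\max\Ext_X/\Ext_Y$ \cite{Ker} and Thurston's formula $d_{\rm Th}(Y,X)=\log\max\ell_X/\ell_Y$ \cite{Thu} show that $d(X,gY)$ and $d_{\rm Th}(gY,X)$ are of type (O3).

The role of the Busemann cocycle is played by
$$
\beta_g(x)=\beta(g,x):=\log\frac{|gx|}{|x|},\qquad\beta(gh,x)=\beta(g,hx)+\beta(h,x).
$$
Any two length functions are comparable, $\langle\cdot,\cdot\rangle$ is bounded, and $\tau(g)\le d(o,go)$. Hence Kerckhoff's formula gives, for each observable $F$,
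\begin{equation}\label{eq:size}
\norm{\beta_g}_\infty+|F(g)|\le CN(g),\qquad\text{where }N(g):=1+d(o,go).
\end{equation}

\subsection{Pseudo-Anosov elements}

A pseudo-Anosov $\varphi$ has laminations $\varphi^\pm$ with $\varphi\varphi^\pm=e^{\pm\tau(\varphi)}\varphi^\pm$. We normalize them by $i(\varphi^-,\varphi^+)=1$. We have $i(\varphi^\pm,x)=0$ only if $x=\varphi^\pm$ in $\PML$. Thus $\varphi^\pm$ fills with every other point of $\PML$.

The iterates $\varphi^k$ converge to $\varphi^+$ locally uniformly on $\PML\smallsetminus\{\varphi^-\}$. Since $i(\varphi^-,\varphi^kx)=e^{k\tau(\varphi)}i(\varphi^-,x)$, it follows that
\begin{equation}\label{eq:NS}
e^{-k\tau(\varphi)}\varphi^kx\longrightarrow i(\varphi^-,x)\,\varphi^+\quad\text{locally uniformly on }\ML\smallsetminus\R_{>0}\varphi^-.
\end{equation}

\begin{lemma}\label{lem:pingpong}
Let $U\subset\PML$ be an open ball and $B\subset U$ a closed ball such that $U^c\times B$ fills. If $w\in\Mod(S)$ satisfies $wU\subset B$, then $w$ is pseudo-Anosov and $w^+\in B$.
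\end{lemma}

\begin{proof}
We have $wB\subset B$ and $w^{-1}U^c\subset U^c$. By Brouwer's theorem, $w$ fixes points $x\in B$ and $\xi\in U^c$. As $i(\xi,x)>0$, there is $\kappa>0$ with $wx=\kappa x$ and $w\xi=\kappa^{-1}\xi$ in $\ML$.

Suppose that $\kappa=1$. Then $w$ preserves $i(\xi,\cdot)+i(x,\cdot)$, which is comparable to $|\cdot|$, so every curve has a finite orbit. Some power of $w$ then fixes each curve of $\cA$, and therefore acts trivially on $\ML$. This contradicts $wU\subset B\subsetneq U$.

So $\kappa\ne1$. A periodic curve would have zero intersection with both $\xi$ and $x$, so there is none, and $w$ is pseudo-Anosov. The forward iterates of a point of $U\smallsetminus\{w^-\}$ stay in $B$ and converge to $w^+$.
\end{proof}

\begin{lemma}\label{lem:closing}
Let $\varphi$ be pseudo-Anosov, and let $g,h\in\Mod(S)$ satisfy $g\varphi^+\ne h^{-1}\varphi^-$ in $\PML$. Then $w_k:=g\varphi^kh$ is pseudo-Anosov for large $k$, and
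$$
w_k^+\to g\varphi^+,\qquad w_k^-\to h^{-1}\varphi^-,\qquad\tau(w_k)-k\tau(\varphi)\to\log i(\varphi^-,hg\varphi^+),
$$
where the first two limits are taken in $\PML$.
\end{lemma}

\begin{proof}
For large $k$, Lemma \ref{lem:pingpong} applies to $w_k$ with arbitrarily small balls around $g\varphi^+$. It applies in the same way to $w_k^{-1}$ around $h^{-1}\varphi^-$. The last limit follows from
$$
e^{\tau(w_k)}=\frac{i(g\varphi^-,w_kw_k^+)}{i(g\varphi^-,w_k^+)}=e^{k\tau(\varphi)}\frac{i(\varphi^-,hw_k^+)}{i(g\varphi^-,w_k^+)}.\qedhere
$$
\end{proof}

\subsection{Length spectra}

\begin{proof}[Proof of Proposition \ref{prop:Delta}]
(1) Let $T\in\Gamma_\mu$ be the $q$-th power of the twist about a curve $\gamma$, with $q\neq0$, and let $\varphi\in\Gamma_\mu$ be pseudo-Anosov. The twist inequality \cite{FLP} reads
$$
\big|i(\varphi^-,T^j\varphi^+)-j|q|\,i(\varphi^-,\gamma)\,i(\gamma,\varphi^+)\big|\le i(\varphi^-,\varphi^+)\qquad(j\geq1).
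$$
So $u_j:=\log i(\varphi^-,T^j\varphi^+)$ is finite for large $j$, and $u_j-\log j$ converges. If $0<l<j$ and $j-l$ is large, Lemma \ref{lem:closing} gives
$$
2u_j-u_{j+l}-u_{j-l}=\lim_{k\to\infty}\big(2\tau(\varphi^kT^j)-\tau(\varphi^kT^{j+l})-\tau(\varphi^kT^{j-l})\big)\in\overline{\Delta(\mu)}.
$$
Let $j\to\infty$ with $l/j\to v\in(0,1)$. We get $-\log(1-v^2)\in\overline{\Delta(\mu)}$ for every such $v$, so $\overline{\Delta(\mu)}=\R$.

(2) The identity belongs to $(\supp\mu)^p$ for some $p\ge1$. A pseudo-Anosov $g\in(\supp\mu)^n$ then also belongs to $(\supp\mu)^{n+p}$. Giving these two expressions the coefficients $n+p$ and $-n$ shows that $p\,\tau(g)\in\Delta(\mu)$.
\end{proof}

\section{Exponential squeezing}\label{sec:squeeze}

We measure squeezing by the cross-ratio
$$
[\xi,\xi';y,y']:=\log\frac{i(\xi,y)\,i(\xi',y')}{i(\xi',y)\,i(\xi,y')},
$$
defined when the four intersection numbers are positive. It depends only on projective classes and is $\Mod(S)$-invariant. It replaces the alternating sum of four distances in \cite[Lemma 2.5]{CK}.

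\subsection{Finite rank of the intersection form}

\begin{proposition}\label{prop:rank}
Let $A,D\subset\PML$ be compact sets such that $D\times A$ fills. Then the functions $\langle\xi,\cdot\rangle|_A$, $\xi\in D$, span a finite-dimensional space.
\end{proposition}

\begin{proof}
Fix a hyperbolic structure $S=\pi\backslash\mathbb H^2$ of finite area. All measured laminations are supported in one compact set $S_0\subset S$. View them as $\pi$-invariant Radon measures on the space of geodesics of $\mathbb H^2$. Then $i(\xi,x)$ is the $(\xi\times x)$-measure of any Borel fundamental domain for $\pi$ in the set of crossing pairs of geodesics \cite{Bon}.

Let $\mathcal L_A$ be the closure of the union of the supports of the elements of $A$, and define $\mathcal L_D$ likewise. Take $\ell\in\mathcal L_A$. It is a limit of leaves of laminations $x_n\in A$, and we may assume that $x_n\to x\in A$. Every leaf of $x$ is a limit of leaves of the $x_n$, and crossing is an open condition. Hence $\ell$ crosses no leaf of $x$. For the same reason, $\ell$ projects to a simple geodesic in $S_0$.

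We claim that $\mathcal L_A\cap\mathcal L_D=\emptyset$. Otherwise some simple complete geodesic in $S_0$ crosses neither some $x\in A$ nor some $\xi\in D$. Its closure is a compact geodesic lamination, so it contains the support of some $\nu\in\ML$. Then $i(\xi,\nu)=i(x,\nu)=0$, a contradiction.

Let $\mathcal C\subset\mathcal L_D\times\mathcal L_A$ be the set of pairs that meet. By the claim they meet transversally, so $\mathcal C$ is open in $\mathcal L_D\times\mathcal L_A$. The intersection point defines a continuous equivariant map $\mathcal C\to\mathbb H^2$ whose image lies over $S_0$. This map is proper, because a limit of pairs meeting in a given compact set still meets there. Thus $\pi$ acts on $\mathcal C$ freely, properly and cocompactly.

Call a Borel product subset of $\mathcal L_D\times\mathcal L_A$ a rectangle. Choose open rectangles $R_1,\dots,R_q$, relatively compact in $\mathcal C$, such that each is disjoint from its nontrivial translates and all their translates cover $\mathcal C$. Then
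$$
\bigcup_{j=1}^q\big(R_j\smallsetminus\pi\cdot(R_1\cup\dots\cup R_{j-1})\big)
$$
is a fundamental domain for $\mathcal C$. By properness, only finitely many translates matter in this formula. So the domain is a finite disjoint union of rectangles $V_k\times W_k$ with relatively compact sides. Therefore
$$
i(\xi,x)=\sum_k\xi(V_k)\,x(W_k)\qquad\text{for all }\xi\in D,\ x\in A.\qedhere
$$
\end{proof}

\begin{corollary}\label{cor:osc}
Let $A,D$ be as above and let $x_0$ be an interior point of $A$. There are $C>0$ and a closed ball $B\subset A$ centered at $x_0$ with the following property. For all $\xi,\xi'\in D$, the function $u=\log\big(i(\xi,\cdot)/i(\xi',\cdot)\big)$ satisfies
$$
\osc_Au\le C\qquad\text{and}\qquad\osc_Bu\le\tfrac12\osc_Au.
$$
\end{corollary}

\begin{proof}
By compactness, $c\le\langle\cdot,\cdot\rangle\le c^{-1}$ on $D\times A$ for some $c>0$. The ratio $R:=\langle\xi,\cdot\rangle/\langle\xi',\cdot\rangle$ takes values in $[c^2,c^{-2}]$ on $A$, and $u-\log R$ is constant. This gives the first bound.

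Let $W\subset C(A)$ be the finite-dimensional space of Proposition \ref{prop:rank}. Its unit ball is equicontinuous. Given $\varepsilon>0$, we can therefore choose $B$ such that $\sup_B|v|\le\varepsilon\sup_A|v|$ for all $v\in W$ with $v(x_0)=0$. Apply this to
$$
v=\langle\xi,\cdot\rangle-R(x_0)\langle\xi',\cdot\rangle=(R-R(x_0))\,\langle\xi',\cdot\rangle.
$$
We obtain $\osc_BR\le2\varepsilon c^{-2}\osc_AR$, and hence $\osc_Bu\le2\varepsilon c^{-6}\osc_Au$. Take $\varepsilon=c^6/4$.
\end{proof}

\subsection{Schottky sets}\label{subsec:schottky}

From now on, $\mu$ is non-elementary. Set
$$
r:=2\#\cA+2\qquad\text{and}\qquad K:=16^{200}(r+1).
$$
Let $\varphi,\psi\in\Gamma_\mu$ be pseudo-Anosov elements without a common fixed point. For $K$ distinct large integers $a$, the $2K$ points $\varphi^a\psi^+$, $\varphi^{-a}\psi^-$ are distinct. Lemma \ref{lem:closing}, applied to $\varphi^a\psi^k\varphi^a$, then gives a set $\cS\subset\Gamma_\mu$ of $K$ pseudo-Anosov elements with $2K$ distinct fixed points. We make the following choices in order.

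First, take pairwise disjoint open neighborhoods $O_s^\pm$ of the points $s^\pm$, $s\in\cS$. There are $c_0>0$ and open balls $U_s^\pm\subset O_s^\pm$ around $s^\pm$ such that
\begin{equation}\label{eq:far}
\langle x,y\rangle\ge c_0\qquad\text{for }x\in U_s^\pm,\ y\notin O_s^\pm.
\end{equation}
Let $M:=\max\langle\cdot,\cdot\rangle$ and $\varepsilon_0:=(c_0/M)^{1/2}$. After shrinking the balls, we also have
\begin{equation}\label{eq:near}
\langle x,y\rangle<c_0\varepsilon_0^2\qquad\text{for }x,y\in U_s^+.
\end{equation}
Next, take a compact neighborhood $A_s\subset U_s^+$ of $s^+$ such that $(U_s^+)^c\times A_s$ fills. Let $B_s\subset A_s$ be the ball around $s^+$ given by Corollary \ref{cor:osc} for these two sets.

Finally, replace the elements of $\cS$ by suitable large powers. We can arrange that $\cS\subset(\supp\mu)^m$ for one integer $m$, and that
\begin{equation}\label{eq:pp}
s\big((U_s^-)^c\big)\subset B_s,\qquad\text{and hence}\qquad s^{-1}\big((U_s^+)^c\big)\subset U_s^-.
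\end{equation}
All these choices depend only on $\supp\mu$. If $\eta$ is the uniform measure on $\cS$, then
\begin{equation}\label{eq:split}
\mu^{*m}=a_0\eta+(1-a_0)\eta'
\end{equation}
for some $a_0\in(0,1)$ and some probability measure $\eta'$.

\subsection{Shadows and alignment}

A \emph{Schottky word of length $n\ge0$} is a random product
$$
Z=w_0s_1w_1\cdots s_nw_n,
$$
where $w_0,\dots,w_n\in\Mod(S)$ are arbitrary but deterministic, and the \emph{letters} $s_1,\dots,s_n$ are independent with law $\eta$. Let $h_k:=w_0s_1\cdots w_{k-1}$ be the part to the left of $s_k$. The \emph{outer} and \emph{inner shadows} of the $k$-th letter are
$$
\Out_k(Z):=h_kU_{s_k}^+\qquad\text{and}\qquad\Inn_k(Z):=h_ks_k\big((U_{s_k}^-)^c\big).
$$
By \eqref{eq:pp},
\begin{equation}\label{eq:shadows}
\Inn_k(Z)\subset h_kB_{s_k}\subset h_kA_{s_k}\subset\Out_k(Z).
\end{equation}

\begin{definition}
Let $I\subset\{1,\dots,n\}$ and $E,E'\subset\PML$. The triple $(E,I,E')$ is \emph{aligned} in $Z$ if
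\begin{itemize}
\item $\Out_l(Z)\subset\Inn_k(Z)$ for all $k<l$ in $I$, and
\item $E\cap\Out_k(Z)=\emptyset$ and $E'\subset\Inn_k(Z)$ for all $k\in I$.
\end{itemize}
\end{definition}

Alignment passes to subsets of $I$. By \eqref{eq:shadows}, the first condition only needs to be checked for consecutive elements of $I$.

\begin{theorem}[Exponential squeezing]\label{thm:squeeze}
There is $C>0$, independent of the word, with the following property. If $I\neq\emptyset$ and $(\{\xi,\xi'\},I,\{y,y'\})$ is aligned, then the cross-ratio is defined and
$$
\big|[\xi,\xi';y,y']\big|\le C\,2^{-\#I}.
$$
\end{theorem}

\begin{proof}
Let $u=\log\big(i(\xi,\cdot)/i(\xi',\cdot)\big)$. For $k\in I$, the points $h_k^{-1}\xi$ and $h_k^{-1}\xi'$ lie outside $U_{s_k}^+$. By Corollary \ref{cor:osc} and invariance of $i$, the function $u$ is finite on $h_kA_{s_k}$, and
$$
\osc_{h_kA_{s_k}}u\le C,\qquad\osc_{h_kB_{s_k}}u\le\tfrac12\osc_{h_kA_{s_k}}u.
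$$
For $k<l$ in $I$, we have $h_lA_{s_l}\subset h_kB_{s_k}$ by \eqref{eq:shadows}. So the oscillation of $u$ on the last inner shadow is at most $C2^{-\#I}$. The cross-ratio equals $u(y)-u(y')$.
\end{proof}

\subsection{Simultaneous alignment}

\begin{proposition}\label{prop:align}
Let $Z$ be a Schottky word of length $n\ge1$. Let $E,E'\subset\PML$ be nonempty deterministic sets with at most $r$ elements each. With probability at least $1-2^{-n}$, there is $I$ such that $\#I\ge0.99n$ and $(E,I,ZE')$ is aligned in $Z$.
\end{proposition}

\begin{proof}
Say that $b\in\Mod(S)$ \emph{shrinks} $s\in\cS$ if $|bz|<\varepsilon_0|z|$ for some $z\in U_s^+$. A given $b$ shrinks at most one element of $\cS$. Indeed, if $z$ and $z'$ witness this for two different elements, then \eqref{eq:far} gives the contradiction
$$
c_0|z||z'|\le i(z,z')=i(bz,bz')<M\varepsilon_0^2|z||z'|=c_0|z||z'|.
$$

Let $v_k:=w_ks_{k+1}\cdots w_n$ be the part of $Z$ to the right of $s_k$. For $1\le j<k$, let $b_{j,k}:=w_js_{j+1}\cdots w_{k-1}$ be the part between $s_j$ and $s_k$.
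\begin{itemize}
\item Call $k$ \emph{right-bad} if $v_kE'$ meets $O_{s_k}^-$. Given $s_{k+1},\dots,s_n$, this has probability at most $r/K$.
\item For $0\le j<k$, call $k$ \emph{left-bad after $j$} if $h_k^{-1}E$ meets $U_{s_k}^+$, or if $j\ge1$ and $b_{j,k}$ shrinks $s_k$. For fixed $j$ and given $s_1,\dots,s_{k-1}$, this has probability at most $(r+1)/K$.
\end{itemize}
Scan $k=1,\dots,n$. Let $j$ be the last index selected so far, with $j=0$ if there is none. Select $k$ if it is neither right-bad nor left-bad after $j$. Let $I$ be the set of selected indices.

We check that $(E,I,ZE')$ is aligned. The conditions on $E$ and $ZE'$ hold by construction. Let $j<k$ be consecutive in $I$, put $b=b_{j,k}$, and pick $x\in E'$. Since $k$ is not right-bad, $z:=s_kv_kx$ lies in $U_{s_k}^+$. Since $j$ is not right-bad, $bz=v_jx$ lies outside $O_{s_j}^-$. As $b$ does not shrink $s_k$, \eqref{eq:near} gives
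$$
\langle bz,bz'\rangle\le\varepsilon_0^{-2}\langle z,z'\rangle<c_0\qquad\text{for all }z'\in U_{s_k}^+.
$$
By \eqref{eq:far}, $bU_{s_k}^+$ is disjoint from $U_{s_j}^-$. Since $h_k=h_js_jb$, this says that $\Out_k(Z)\subset\Inn_j(Z)$.

Suppose now that $\#I<0.99n$. Then there is a set $J$ of at least $n/200$ indices which are all right-bad, or all left-bad after their predecessors in $I\cup\{0\}$. Fix deterministic candidates for $I$ and $J$; there are at most $4^n$ pairs. Expose the letters from right to left for the first event, and from left to right for the second. Each event then has probability at most $((r+1)/K)^{n/200}=16^{-n}$. The total is at most $2\cdot4^n\cdot16^{-n}\le2^{-n}$.
\end{proof}

\section{Spectral gap of the transfer operators}\label{sec:gap}

For $t\in\R$ and a bounded function $f:\PML\to\C$, define
$$
P_tf(x):=\sum_g\mu(g)\,\e(t\beta(g,x))\,f(gx).
$$
By the cocycle relation, $P_t^nf(x)=\E\big[\e(t\beta(\omega_n,x))f(\omega_nx)\big]$. Clearly $\norm{P_tf}_\infty\le\norm f_\infty$. The analytic input for the limit theorems is the next statement.

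\begin{theorem}\label{thm:gap}
There is a unital Banach algebra $(\cB,\norm\cdot)$ of bounded functions on $\PML$, depending only on $\supp\mu$, such that $\norm\cdot\ge\norm\cdot_\infty$ and the following hold.
\begin{enumerate}
\item For all $g\in\Mod(S)$, $t\in\R$ and $f\in\cB$,
$$
\norm{f\circ g}\le\norm f,\qquad\norm{\beta_g}\le CN(g),\qquad\norm{\e(t\beta_g)}\le C(1+|t|).
$$
\item The map $t\mapsto P_t$ is continuous in operator norm. It is $C^k$ if $\mu$ has finite $k$-th moment.
\item There is $t_0>0$ such that $\norm{P_t^n-\lambda(t)^n\Pi_t}\le C\theta^n$ for $|t|\le t_0$. Here $\lambda(t)$ is a simple isolated eigenvalue with spectral projection $\Pi_t$, both as regular as $P_t$. Moreover $\lambda(0)=1$, $\Pi_01=1$ and $\lambda(-t)=\overline{\lambda(t)}$.
\item If $\Delta(\mu)\ne\{0\}$ and $\mu$ has finite first moment, then $|\lambda(t)|\le1-ct^2$ near $0$ for some $c>0$.
\item If $\Delta(\mu)$ is dense and $J\subset\R\smallsetminus\{0\}$ is compact, then $\norm{P_t^n}\le C\theta^n$ for $t\in J$, with $C$ and $\theta$ depending on $J$.
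\end{enumerate}
\end{theorem}

Parts (1)--(3) come from squeezing, and parts (4) and (5) from insertion.

\subsection{An invariant norm}

Put $\rho:=3/4$. For a bounded function $f$ on $\PML$, let
$$
[f]:=\sup_{n\ge0}\ \sup_{Z,x,y}\ \rho^{-n}\,\E|f(Zx)-f(Zy)|,
$$
where $Z$ ranges over Schottky words of length $n$ and $x,y$ over $\PML$. Let $\cB$ be the space of functions with $\norm f:=\norm f_\infty+[f]<\infty$.

The seminorm $[\cdot]$ is lower semicontinuous under pointwise limits, and $[ff']\le[f]\norm{f'}_\infty+\norm f_\infty[f']$. So $\cB$ is a Banach algebra. Taking $n=0$ gives $\osc f\le[f]$.

\begin{proof}[Proof of Theorem \ref{thm:gap}(1)--(3)]
(1) If $Z$ is a Schottky word, then so is $gZ$. Hence $[f\circ g]\le[f]$.

Apply Proposition \ref{prop:align} with $E=\cA\cup g^{-1}\cA$ and $E'=\{x,y\}$. On the resulting event, Theorem \ref{thm:squeeze} shows that the numbers $\log\big(i(\xi,Zx)/i(\xi,Zy)\big)$, $\xi\in E$, lie in an interval of length $C\rho^n$. This interval also contains $\log(|Zx|/|Zy|)$ and $\log(|gZx|/|gZy|)$. Thus
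$$
\Prob\big(|\beta_g(Zx)-\beta_g(Zy)|>C\rho^n\big)\le2^{-n},
$$
with $C$ independent of $g$. Together with \eqref{eq:size}, this gives the other two bounds.

(2) The map $t\mapsto\e(t\beta_g)\in\cB$ is an exponential in a Banach algebra. By (1), its $k$-th derivative has norm at most $C^{k+1}N(g)^k(1+|t|)$. So the series defining $P_t$ converges locally uniformly in operator norm. Its first $k$ derivatives do so as well if the $k$-th moment is finite.

(3) Fix $T>0$ and let $|t|\le T$. Put $f_g:=\e(t\beta_g)\cdot(f\circ g)$. For a Schottky word $Z$ of length $n$,
$$
\E|f_g(Zx)-f_g(Zy)|\le\E|f(gZx)-f(gZy)|+\rho^n[\e(t\beta_g)]\,\norm f_\infty.
$$
The first term on the right is at most $\rho^n[f]$. Its $\eta$-average in $g$ is at most $\rho^{n+1}[f]$, because $gZ$ is then a Schottky word of length $n+1$. By \eqref{eq:split}, we get $[P_t^mf]\le\vartheta[f]+C\norm f_\infty$, where $\vartheta:=1-a_0+a_0\rho<1$. Iterating,
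\begin{equation}\label{eq:LY}
[P_t^{km}f]\le\vartheta^k[f]+C_T\norm f_\infty\qquad(|t|\le T,\ k\ge0).
\end{equation}

For $t=0$ the last term is absent, so $\osc P_0^nf\le[P_0^nf]\le\vartheta^{\lfloor n/m\rfloor}[f]$. All later iterates take values in the closed convex hull of the values of $P_0^nf$. Hence $P_0^nf$ converges to a constant $\Pi_0f$, and $\norm{P_0^n-\Pi_0}\le2\vartheta^{\lfloor n/m\rfloor}$. Now (3) follows from (2) and the perturbation theory of a simple isolated eigenvalue \cite{Kat}. The symmetry of $\lambda$ comes from $P_{-t}\bar f=\overline{P_tf}$.
\end{proof}

\subsection{Translations by insertion}

Fix an element $s_*\in\cS$. The next lemma is our version of the translation estimate in the proof of \cite[Theorem 4.6]{CK}.

\begin{lemma}\label{lem:insert}
Let $\delta\in\Delta(\mu)$ and $\varepsilon>0$. There are $n_*\geq 1$ and $a,b\in(\supp\mu)^{n_*}$ such that
$$
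\left|\log\frac{i(\xi,ax)}{i(\xi,bx)}-\delta\right|<\varepsilon\qquad\text{for all }\xi\notin U_{s_*}^+,\ x\notin U_{s_*}^-.
$$
\end{lemma}

\begin{proof}
Write $\delta=\sum_{j=1}^qm_j\tau(g_j)$ as in Definition \ref{def:Delta}, and put $g_0=g_{q+1}=s_*$. For $0\le j\le q$, choose $e_j\in\cS$ with $g_{j+1}^+\notin U_{e_j}^-$ and $g_j^-\notin U_{e_j}^+$. By \eqref{eq:pp}, $e_jg_{j+1}^+\ne g_j^-$ in $\PML$. So $\kappa:=\prod_{j=0}^qi(g_j^-,e_jg_{j+1}^+)$ is positive. For large $k$, set
$$
a_k:=s_*^k\,e_0\,g_1^{k+m_1}e_1\cdots g_q^{k+m_q}e_q\,s_*^k,\qquad
b_k:=s_*^k\,e_0\,g_1^{k}e_1\cdots g_q^{k}e_q\,s_*^k.
$$
Since $\sum m_jn_j=0$, these belong to the same power of $\supp\mu$.

Let $\tau_*:=\sum_{j=0}^{q+1}\tau(g_j)$. Applying \eqref{eq:NS} to each power, from right to left, gives
$$
e^{-k\tau_*}a_kx\to e^\delta\kappa\,i(s_*^-,x)\,s_*^+,\qquad e^{-k\tau_*}b_kx\to\kappa\,i(s_*^-,x)\,s_*^+,
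$$
uniformly over $x\notin U_{s_*}^-$ with $|x|=1$. Now intersect with $\xi\notin U_{s_*}^+$, $|\xi|=1$. Both $i(s_*^-,x)$ and $i(\xi,s_*^+)$ are bounded away from zero, so any large $k$ works.
\end{proof}

\begin{proposition}\label{prop:cancel}
Let $\delta\in\Delta(\mu)$ be positive and let $H>0$. There are $n\ge1$ and $c>0$ such that
$$
\norm{P_t^nf}_\infty\le1-ct^2
$$
whenever $0<|t|\le1/\delta$, $\norm f_\infty\le1$ and $[f]\le H|t|$.
\end{proposition}

\begin{proof}
Take $n_*,a,b$ from Lemma \ref{lem:insert} with $\varepsilon=\delta/2$. Choose $l\ge1$ with $4\rho^lH\le\delta/16$, and put $n:=(l+1)m+n_*$. Let $s,s_1,\dots,s_l$ be independent with law $\eta$, and set
$$
Z:=s_1\cdots s_l,\qquad w:=Zas,\qquad w':=Zbs.
$$
These range over a fixed finite subset of $\supp\mu^{*n}$. Let $2c_1$ be the least $\mu^{*n}$-mass of a point in this subset.

Fix $x\in\PML$. With probability at least $1-(1+\#\cA)/K\ge3/4$, we have $x\notin U_s^-$ and $(s_1\cdots s_{l-1})^{-1}\cA\cap U_{s_l}^+=\emptyset$. In that case \eqref{eq:pp} gives $sx\in U_s^+$ and $Z^{-1}\cA\subset U_{s_l}^-$. So Lemma \ref{lem:insert} applies to the pairs $(Z^{-1}\alpha,sx)$, $\alpha\in\cA$. Summing over $\alpha$, we find
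\begin{equation}\label{eq:shift}
u:=\beta(w,x)-\beta(w',x)\in[\delta/2,\,3\delta/2].
\end{equation}
On the other hand, conditioning on $s$ gives $\E|f(wx)-f(w'x)|\le\rho^lH|t|$. By Markov's inequality, with probability at least $3/4$,
\begin{equation}\label{eq:close}
|f(wx)-f(w'x)|\le\delta|t|/16.
\end{equation}

Pick an outcome satisfying both \eqref{eq:shift} and \eqref{eq:close}. Let $z:=\e(t\beta(w,x))f(wx)$, and define $z'$ in the same way from $w'$. Since $|tu|\le3/2$, we have $|\e(tu)-1|\ge\delta|t|/4$. If $|z|\le1/2$, then $|z+z'|\le3/2$. Otherwise
$$
|z-z'|\ge\tfrac12|\e(tu)-1|-|f(wx)-f(w'x)|\ge\delta|t|/16,
$$
and the parallelogram law gives $|z+z'|^2\le4-\delta^2t^2/256$. In both cases $|z+z'|\le2-\delta^2t^2/1024$. Therefore
$$
|P_t^nf(x)|\le1-2c_1+c_1|z+z'|\le1-c_1\delta^2t^2/1024.\qedhere
$$
\end{proof}

\subsection{Proof of the spectral gap}

\begin{proof}[Proof of Theorem \ref{thm:gap}(4) and (5)]
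(4) The map $t\mapsto\Pi_t1$ is $C^1$ and equals the constant function $1$ at $t=0$. So for small $t$, the eigenfunction $f=\Pi_t1/\norm{\Pi_t1}_\infty$ satisfies $[f]\le H|t|$ for some fixed $H$. Proposition \ref{prop:cancel} gives $|\lambda(t)|^n\le1-ct^2$ for a fixed $n$, which implies the claim.

(5) Suppose that $0<t_1\le|t|\le T$ on $J$. By density, there is $\delta\in\Delta(\mu)\cap(0,1/T]$. With $C_T>0$ from \eqref{eq:LY}, consider the equivalent norm
$$
\norm f':=\max\{\norm f_\infty,\,[f]/(4C_T)\}.
$$
Apply Proposition \ref{prop:cancel} with $H=4C_T/t_1$. Choose $k$ with $km\ge n$ and $\vartheta^k\le1/4$. If $\norm f'\le1$ and $t\in J$, then
$$
\norm{P_t^{km}f}_\infty\le\norm{P_t^nf}_\infty\le1-ct_1^2\qquad\text{and}\qquad[P_t^{km}f]\le2C_T.
$$
So $P_t^{km}$ is a strict contraction for $\norm\cdot'$, uniformly on $J$. Since $\norm{P_t}$ is bounded on $J$, the claim follows.
\end{proof}

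\section{Distances and stretch factors}\label{sec:ends}

Observables are not cocycles. We show here that their difference from the cocycle is essentially determined by the two ends of a random product. Fix an observable $F$ and a curve $\alpha_0\in\cA$, and put
$$
D(g):=F(g)-\beta(g,\alpha_0).
$$

\begin{theorem}\label{thm:ends}
There are $C>0$ and $\theta\in(0,1)$ with the following property. Let $g\in\Mod(S)$, and let $\omega,\omega'$ be independent with law $\mu^{*k}$. With probability at least $1-C\theta^k$, the element $\omega g\omega'$ is pseudo-Anosov and
$$
|D(\omega g\omega')-D(\omega\omega')|\le C\theta^k.
$$
\end{theorem}

In other words, inserting $g$ changes every observable by nearly the same amount. We first treat Schottky words.

\begin{proposition}\label{prop:ends}
There are $C$ and $n_0$ with the following property. Let $Z,Z'$ be independent Schottky words of length $n\ge n_0$, and let $g\in\Mod(S)$. With probability at least $1-3\cdot4^{-n}$, the element $ZgZ'$ is pseudo-Anosov and
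$$
|D(ZgZ')-D(ZZ')|\le C\,2^{-n/3}.
$$
\end{proposition}

\begin{proof}
Write $v:=ZgZ'$, $v':=ZZ'$ and $\varepsilon_n:=2^{-n/3}$. Let $E$ consist of $\cA$ and of the laminations $\gamma,\gamma'$ appearing in the definition of $F$, if any.

The products $v$, $v'$ and $Z'Z$ are Schottky words of length $2n$ in the same letters. Apply Proposition \ref{prop:align} to each of them with $E'=E$. With probability at least $1-3\cdot4^{-n}$, we obtain three aligned sets, and all but $0.06n$ letters belong to each of the three. We work on this event.

Let $I$ and $I'$ index these common letters in $Z$ and in $Z'$. For large $n$, we can choose $p\in I$ with at least $n/3$ elements of $I$ on each side. Choose $p'\in I'$ in the same way. Define
$$
P:=\Out_p(Z)^c\qquad\text{and}\qquad Q:=Z'^{-1}\Inn_{p'}(Z').
$$
Let $u\in\{v,v'\}$. In the word $u$, the letters of $Z$ keep their shadows, while the shadows of the letters of $Z'$ are translated by $uZ'^{-1}$. So alignment in $u$ gives, for $k\in I$ and $l\in I'$,
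\begin{gather}
uQ\subset\Inn_k(Z),\qquad Z'u^{-1}P\cap\Out_l(Z')=\emptyset,\label{eq:PQ}\\
E\subset P\cap Q,\qquad Z'E\subset\Inn_l(Z').\label{eq:E}
\end{gather}
Alignment in $Z'Z$ gives $Z'\Out_p(Z)\subset\Inn_{p'}(Z')$, that is,
\begin{equation}\label{eq:cyclic}
\Out_p(Z)\subset Q.
\end{equation}

\medskip
\noindent{\bf Step 1.} We show that there is $R\in\R$ such that
\begin{equation}\label{eq:R}
\log\frac{i(\xi,vx)}{i(\xi,v'x)}=R+O(\varepsilon_n)\qquad\text{for all }\xi\in P,\ x\in Q,
\end{equation}
with both intersection numbers positive.

Let $\xi,\xi'\in P$ and $x,x'\in Q$. By \eqref{eq:PQ}, Theorem \ref{thm:squeeze} applies in $Z$ to the indices $k\ge p$ of $I$. It gives
$$
[\xi,\xi';vx,v'x]=O(\varepsilon_n).
$$
It also applies in $Z'$ to the indices $l\le p'$ of $I'$, and gives
$$
[Z'v^{-1}\xi,Z'v'^{-1}\xi;Z'x,Z'x']=O(\varepsilon_n).
$$
These two cross-ratios are the variations of the left side of \eqref{eq:R} in $\xi$ and in $x$. This proves \eqref{eq:R}.

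\medskip
\noindent{\bf Step 2.} Let $\xi$ run through $\cA$ in \eqref{eq:R}. For $x\in Q$, we get $\log(|vx|/|v'x|)=R+O(\varepsilon_n)$ and $\mathsf d(vx,v'x)=O(\varepsilon_n)$. So every length function $f$ satisfies
\begin{equation}\label{eq:f}
\log f(vx)-\log f(v'x)=R+O(\varepsilon_n)\qquad\text{for all }x\in Q.
\end{equation}
In particular, $\beta(v,\alpha_0)-\beta(v',\alpha_0)=R+O(\varepsilon_n)$. The estimate on $D$ is therefore equivalent to
\begin{equation}\label{eq:goal}
F(v)-F(v')=R+O(\varepsilon_n).
\end{equation}
For type (O1), this is \eqref{eq:f}. For type (O2), it is \eqref{eq:R}, since a positive intersection number of two curves is at least $1$.

\medskip
\noindent{\bf Step 3.} Let $F$ be of type (O3). By \eqref{eq:f}, it is enough to show that the maximum defining $F(u)$ is attained in $Q$, for $u\in\{v,v'\}$.

Let $x\notin Q$ with $|x|=1$, and let $\alpha\in\cA$. For $l>p'$ in $I'$, the point $Z'x$ lies outside $\Out_l(Z')\subset\Inn_{p'}(Z')$. By \eqref{eq:PQ}, $Z'u^{-1}\alpha$ also lies outside $\Out_l(Z')$. Apply Theorem \ref{thm:squeeze} in $Z'$ to these indices, using \eqref{eq:E}, and translate by $Z'^{-1}$. This gives
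$$
[x,u^{-1}\alpha;\alpha',\alpha'']=O(\varepsilon_n)\qquad\text{for all }\alpha',\alpha''\in\cA.
$$
Hence $\mathsf d(x,u^{-1}\alpha)=O(\varepsilon_n)$. The function $\langle\cdot,\cdot\rangle$ is uniformly continuous and vanishes on the diagonal. So $\langle x,u^{-1}\alpha\rangle\le\varepsilon_n'$ for a deterministic sequence $\varepsilon_n'\to0$, and
$$
|ux|=\sum_{\alpha\in\cA}i(u^{-1}\alpha,x)\le\varepsilon_n'\sum_{\alpha\in\cA}|u^{-1}\alpha|=\varepsilon_n'\sum_{\alpha'\in\cA}|u\alpha'|.
$$
Both $f$ and $f'$ are comparable to $|\cdot|$. If $n_0$ is large, it follows that $f(ux)/f'(x)<f(u\alpha')/f'(\alpha')$ for some $\alpha'\in\cA$. So the maximum is not attained at $x$.

\medskip
\noindent{\bf Step 4.} By \eqref{eq:cyclic} and \eqref{eq:PQ}, each $u\in\{v,v'\}$ satisfies
$$
u\Out_p(Z)\subset\Inn_k(Z)\qquad\text{for all }k\in I.
$$
Taking $k=p$, we see that Lemma \ref{lem:pingpong} applies to $h_p^{-1}uh_p$ and the balls $B_{s_p}\subset U_{s_p}^+$. So $u$ is pseudo-Anosov and $u^+\in\Out_p(Z)\subset Q$. Being fixed by $u$, the point $u^+$ lies in $\Inn_k(Z)$ for all $k\in I$.

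It remains to prove \eqref{eq:goal} for $F=\tau$. Since $e^{\tau(u)}=i(\alpha_0,uu^+)/i(\alpha_0,u^+)$, we have
$$
\tau(v)-\tau(v')=\log\frac{i(\alpha_0,vv^+)}{i(\alpha_0,v'v^+)}+[v'^{-1}\alpha_0,\alpha_0;v^+,v'^+].
$$
The first term is $R+O(\varepsilon_n)$ by \eqref{eq:R}. The point $\alpha_0$ lies outside $\Out_p(Z)$. So does $v'^{-1}\alpha_0$, because $v'$ maps $\Out_p(Z)$ into itself. Theorem \ref{thm:squeeze}, applied in $Z$ to the indices $k\ge p$ of $I$, bounds the second term by $O(\varepsilon_n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ends}]
Cut each of $\omega$ and $\omega'$ into $\lfloor k/m\rfloor$ blocks of $m$ steps and a remainder. By \eqref{eq:split}, each block can be sampled by tossing a coin and then drawing from $\eta$ or from $\eta'$. Outside an event of probability $C\theta^k$, each of $\omega,\omega'$ has at least $n:=\lfloor a_0k/(2m)\rfloor$ blocks drawn from $\eta$.

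Condition on the coins, and on all factors except the first $n$ such blocks in each product. Then $\omega$ and $\omega'$ are independent Schottky words of length $n$, and Proposition \ref{prop:ends} applies. Small values of $k$ are absorbed in $C$.
\end{proof}

\section{Limit theorems}\label{sec:limit}

\subsection{Characteristic functions}

Let $F$ be an observable, and set $\chi_n(t):=\E\,\e(tF(\omega_n))$.

\begin{proposition}\label{prop:char}
Let $\mu$ be non-elementary.
\begin{enumerate}
\item If $\Delta(\mu)$ is dense, then $\chi_n\to0$ exponentially fast, uniformly on each compact subset of $\R\smallsetminus\{0\}$.
\item If $\mu$ has finite second moment, then there is $t_1>0$ such that
$$
\chi_n(t)=\lambda(t)^n\big(1+O(|t|)\big),
$$
uniformly in $n\ge0$ and $|t|\le t_1$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $n\ge2k$, write $\omega_n=\omega g\omega'$, where $\omega$ and $\omega'$ consist of the first and last $k$ steps. Then
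$$
F(\omega_n)=D(\omega g\omega')+\beta(\omega',\alpha_0)+\beta(g,\omega'\alpha_0)+\beta(\omega,g\omega'\alpha_0).
$$
Use Theorem \ref{thm:ends}, conditionally on $g$, to replace the first term by $D(\omega\omega')$. Then integrate over $g$. For $t$ in a bounded set, we obtain
\begin{equation}\label{eq:char}
\chi_n(t)=\E\Big[\e\big(tD(\omega\omega')+t\beta(\omega',\alpha_0)\big)\,\big(P_t^{n-2k}\e(t\beta_\omega)\big)(\omega'\alpha_0)\Big]+O(\theta^k).
\end{equation}
By Theorem \ref{thm:gap}(1), $\norm{\e(t\beta_\omega)}$ is bounded independently of $\omega$. Taking $k=\lfloor n/3\rfloor$ and using Theorem \ref{thm:gap}(5) proves (1).

For (2), let $|t|\le t_0$. By Theorem \ref{thm:gap}(3), \eqref{eq:char} takes the form
$$
\chi_n(t)=\lambda(t)^{n-2k}c_k(t)+O(\theta^k+\theta^{n-2k}),
$$
where $c_k(t)$ does not depend on $n$. Use this for $n$ and for $n+1$, with the same $k=\lfloor n/3\rfloor$. For some $\theta_1\in(0,1)$, we get
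$$
r_n(t):=\chi_{n+1}(t)-\lambda(t)\chi_n(t)=O(\theta_1^n).
$$
By \eqref{eq:size}, $\E F(\omega_n)^2\le C(n+1)^2$. Since $\lambda$ is $C^2$, so is $r_n$, and $|r_n''|\le C(n+1)^2$. On $[-t_0,t_0]$, Taylor's formula gives
$$
\norm{r_n'}_\infty\le2h^{-1}\norm{r_n}_\infty+h\norm{r_n''}_\infty\qquad(0<h\le t_0).
$$
Take $h=t_0\theta_1^{n/2}$. As $r_n(0)=0$, we conclude that $|r_n(t)|\le C|t|\theta_2^n$ for some $\theta_2\in(0,1)$.

Choose $t_1\le t_0$ such that $|\lambda(t)|\ge\theta_2^{1/2}$ for $|t|\le t_1$. For such $t$,
$$
\frac{\chi_n(t)}{\lambda(t)^n}=\chi_0(t)+\sum_{j=0}^{n-1}\frac{r_j(t)}{\lambda(t)^{j+1}}=1+O(|t|).\qedhere
$$
\end{proof}

Suppose that $\mu$ has finite second moment. Since $\lambda$ is $C^2$ and $\lambda(-t)=\overline{\lambda(t)}$, there are real numbers $L$ and $\sigma^2$ with
\begin{equation}\label{eq:lambda}
\log\lambda(t)=\sqrt{-1}\,Lt-\tfrac12\sigma^2t^2+o(t^2).
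\end{equation}
They do not depend on $F$. With a finite third moment, the error term is $O(|t|^3)$. Proposition \ref{prop:char}(2) now gives
\begin{equation}\label{eq:pointwise}
\e(-tL\sqrt n)\,\chi_n(t/\sqrt n)\longrightarrow e^{-\sigma^2t^2/2}\qquad\text{for all }t\in\R.
\end{equation}
So $\sigma^2\ge0$ is the variance in the central limit theorem. Taking $F(g)=d(o,go)$ shows that $L$ is the drift. If $\Delta(\mu)\ne\{0\}$, then $\sigma>0$ by Theorem \ref{thm:gap}(4).

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:general}]
(1) Let $u$ be a continuous integrable function whose Fourier transform $\hat u(t)=\int u(v)\e(-tv)\,dv$ has compact support. By Fourier inversion,
$$
\sqrt n\,\E\,u(F_n-nL-y)=\frac1{2\pi}\int_\R\e(-ty/\sqrt n)\,G_n(t)\,dt,
$$
where $G_n(t):=\hat u(t/\sqrt n)\,\e(-tL\sqrt n)\,\chi_n(t/\sqrt n)$.

After decreasing $t_1$, Proposition \ref{prop:char}(2) and Theorem \ref{thm:gap}(4) give $|G_n(t)|\le Ce^{-ct^2}$ for $|t|\le t_1\sqrt n$. By Proposition \ref{prop:char}(1), the integral of $|G_n|$ over $|t|>t_1\sqrt n$ tends to zero. With \eqref{eq:pointwise}, this shows that $G_n\to\hat u(0)e^{-\sigma^2t^2/2}$ in $L^1(\R)$. Hence
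$$
\sup_{y\in\R}\left|\sigma\sqrt{2\pi n}\;\E\,u(F_n-nL-y)-e^{-\frac{y^2}{2\sigma^2n}}\int u\right|\longrightarrow0.
$$
For each $\varepsilon>0$, there are functions $u^-\le\mathbf 1_{[a,b]}\le u^+$ of this kind with $\int(u^+-u^-)<\varepsilon$, for instance Selberg's functions \cite{Vaa}. This proves \eqref{eq:LLT}.

(2) Let $\tilde\chi_n$ be the characteristic function of $(F_n-nL)/(\sigma\sqrt n)$. If $c>0$ is small and $|t|\le c\sqrt n$, then Proposition \ref{prop:char}(2) and \eqref{eq:lambda} give
$$
\tilde\chi_n(t)=\exp\big(-t^2/2+O(|t|^3/\sqrt n)\big)\big(1+O(|t|/\sqrt n)\big).
$$
After decreasing $c$, it follows in the same range that
$$
|\tilde\chi_n(t)-e^{-t^2/2}|\le Cn^{-1/2}(|t|+|t|^3)e^{-t^2/4}.
$$
By Esseen's smoothing inequality \cite[XVI.3]{Fel}, the left side of \eqref{eq:BE} is at most
$$
\frac1\pi\int_{-c\sqrt n}^{c\sqrt n}\frac{|\tilde\chi_n(t)-e^{-t^2/2}|}{|t|}\,dt+\frac C{c\sqrt n}=O(n^{-1/2}).
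$$

(3) The Fourier coefficients of the law of $F_n$ modulo $c$ are $\chi_n(2\pi j/c)$, $j\in\Z$. For $j\ne0$, they tend to zero by Proposition \ref{prop:char}(1).
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:LLT} and \ref{thm:BE}]
If $\Gamma_\mu=\Mod(S)$, then $\mu$ is non-elementary, and $\Delta(\mu)$ is dense by Proposition \ref{prop:Delta}(1). So Theorem \ref{thm:general} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:analytic}]
Let $G$ be the common finite support. The algebra $\cB$ is the same for all measures in the simplex, and it contains $\beta_g$ for $g\in G$. So the formula for $P_t$ defines a holomorphic family of operators on $\cB$, with parameter $(\mu,t)\in\C^G\times\C$.

At a point $(\mu,0)$ with $\mu$ in the simplex, the eigenvalue $1$ is simple and isolated. It therefore extends to a holomorphic function $\lambda(\mu,t)$ nearby \cite{Kat}. By \eqref{eq:lambda}, $L$ and $\sigma^2$ are constant multiples of the first two $t$-derivatives of $\log\lambda(\mu,t)$ at $t=0$.
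\end{proof}

\begin{remark}\label{rem:necessary}
By Theorem \ref{thm:ends}, $\omega_n$ is pseudo-Anosov outside an event of exponentially small probability. The translation lengths of the pseudo-Anosov elements of $(\supp\mu)^n$ lie in a single coset of $\Delta(\mu)$.

If $\Delta(\mu)$ is not dense, this coset misses an interval of fixed length within bounded distance of $nL$. So \eqref{eq:LLT} fails for $F=\tau$. If $\Delta(\mu)=\{0\}$, the coset is one point, and \eqref{eq:BE} fails as well.
\end{remark}

\end{document}
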